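# SQuaRT: Single-Qubit Recursive Tomography of Matrix Product States in Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Matrix product states are the standard low-rank tensor model for one-dimensional quantum systems, but existing tomography methods with guarantees either use entangling operations or assume that short-range marginals determine the state. We propose Single-Qubit Recursive Tomography (SQuaRT), which needs neither. For every fixed bond dimension, SQuaRT learns an arbitrary $n$-qubit matrix product state to error $\varepsilon$ from adaptive single-qubit measurements, with sample size and running time polynomial in $n$ and $1/\varepsilon$. No injectivity, translation invariance, or lower bound on the Schmidt coefficients is required. The main ingredient is a sketching theorem: every operator supported on a subspace of bounded bond dimension can be stably reconstructed from measurements that act on one qubit at a time. In particular, such subspaces cannot hide data beyond a polynomial factor. Adaptivity is necessary already at bond dimension two.

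**Keywords:** adaptive measurement; data hiding; matrix product state; quantum state tomography; tensor sketching

## 1 Introduction

A matrix product state (MPS) describes $n$ qubits by a tensor whose rank across every cut of the line is at most a bond dimension $D$ (Pérez-García et al., 2007). It has only $O(nD^2)$ parameters. To our knowledge, however, no polynomial-time method learns a general MPS by measuring one qubit at a time, even when $D$ is fixed. We propose Single-Qubit Recursive Tomography (SQuaRT) and prove that it does so for every fixed $D$. The guarantee also covers a class of mixed states and tolerates small preparation errors.

Two examples show the difficulty. First, consider
$$2^{-1/2}(a_1\otimes\cdots\otimes a_n\pm b_1\otimes\cdots\otimes b_n),\tag{1}$$
where each $(a_i,b_i)$ is an unknown orthonormal basis. The sign affects no proper marginal, and a measurement detects it only if its bases are matched to the state. Second, an MPS may have Schmidt coefficients at many scales. A coefficient too small to estimate at one cut becomes a model error that can mask a larger coefficient at a later cut. A method that loses a fixed factor at each cut therefore fails on long chains.

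There is a well-developed literature on MPS tomography with entangling operations. Cramer et al. (2010) and Landon-Cardinal et al. (2010) disentangle the state from one end by a sequence of multi-qubit unitaries. Bakshi et al. (2025) extend this approach to agnostic learning. Qin et al. (2024) obtain polynomial sample bounds for matrix product operators from global random measurements. All of these methods act coherently on several qubits.

A second group of methods reconstructs the state from marginals on short windows (Cramer et al., 2010; Baumgratz et al., 2013; Lanyon et al., 2017; Fanizza et al., 2023). Single-qubit measurements suffice, but there are two limitations. First, the guarantees require injectivity or local invertibility, which fails for (1). Second, the cost is exponential in the window length and depends on a condition number that is not controlled by $D$. Qin et al. (2026) review the area and identify the power of adaptive measurements for structured states as an open direction.

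Recent work on certification shows that single-qubit measurements can detect global structure. Huang et al. (2024) certify almost all pure states, and Gupta et al. (2025) certify every pure state using adaptivity. These methods test one known vector. Learning an MPS piece by piece requires tomography of mixed marginals, and mixed states can hide information from local measurements (DiVincenzo et al., 2002; Lancien and Winter, 2013).

SQuaRT overcomes these obstacles in two steps. We first show that an operator on a subspace of bounded bond dimension can be compressed into polynomially many locally measurable numbers and stably reconstructed from them. We then apply such reconstructions in $D$ passes. Each pass resolves the intervals on which a given number of Schmidt coefficients stay large. Within a pass, the error made at one cut is removed at the next, so precision is lost only $D$ times.

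Three ingredients come from earlier work. The balanced measurement of Lemma C.1 follows Walgate et al. (2000) and Gupta et al. (2025). Identity (3) is the Richardson iteration used to reduce error in iterated matrix products (Ahmadinejad et al., 2020; Cohen et al., 2021; Pyne and Vadhan, 2021). The eigenvector step in Lemma B.2 adapts the rank-reduction proof of Burnside's theorem by Halperin and Rosenthal (1980).

We make three contributions. First, we construct SQuaRT (Section 2) and prove its polynomial guarantee (Theorem 3.1). Second, we prove the sketching theorem on which it rests (Theorem 3.2). Third, we deduce that states of bounded bond dimension admit only polynomial data hiding (Corollary 3.3). The degrees of our polynomials depend on $D$. We do not obtain a bound that is polynomial in $n$ and $D$ jointly.

## 2 Methodology

### 2.1 Background

The qubits are numbered $1,\dots,n$, with $n\ge2$. For cuts $0\le s\le t\le n$, the interval $(s,t]$ contains qubits $s+1,\dots,t$. We write $\mathcal H_J$ for the Hilbert space of an interval $J$, $\rho_J$ for the marginal of a state $\rho$, and $\|\cdot\|_1$ for the trace norm.

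A state on an interval has *width* at most $D$ if its marginal on every initial segment has rank at most $D$. For pure states this is the bond dimension. Taking Schmidt decompositions of a purification shows that a state $\sigma$ of width at most $D$ has $\operatorname{rank}\sigma_J\le D^2$ for every interval $J$.

A *support system* of size $w$ consists of subspaces $\mathcal S_J\subseteq\mathcal H_J$ of dimension at most $w$, one for each nonempty interval, such that
$$\mathcal S_{J\cup J'}\subseteq\mathcal S_J\otimes\mathcal S_{J'}\quad\text{for adjacent }J,J'.$$
The supports of the marginals of a state form a support system. Sums of support systems are support systems, and the property survives enlarging the one-qubit spaces to $\mathbb C^2$.

A *chain* $A$ of width $D$ is a sequence of contractions $A_t:\mathbb C^D\to\mathbb C^2\otimes\mathbb C^D$. Their composition over $(s,t]$ is a contraction $A_{s,t}:\mathbb C^D\to\mathcal H_{(s,t]}\otimes\mathbb C^D$. Its *entries* are the $D^2$ vectors $e_j^\dagger A_{s,t}e_i\in\mathcal H_{(s,t]}$. Here and below we omit identity factors.

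In a support system of size $w$, any orthonormal basis of $\mathcal S_{(s,t]}$ consists of entries of a chain of width $w$. To see this, use the inclusions $\mathcal S_{(u-1,t]}\subseteq\mathbb C^2\otimes\mathcal S_{(u,t]}$, with $\mathcal S_{(t,t]}=\mathbb C$, and pad them by zeros.

A *sequential measurement* measures the qubits of an interval from left to right, each in an orthonormal basis that may depend on earlier outcomes. Its outcomes $o$ label an orthonormal basis of product vectors. A *test* is an operator $O=\sum_oc(o)|o\rangle\langle o|$ with complex weights $|c(o)|\le1$. One copy of $\rho$ gives an unbiased estimate of $\operatorname{tr}(O\rho)$ of modulus at most one. A tensor product of tests on consecutive intervals is a test.

### 2.2 Local Sketches

A *sketch* on an interval is a linear map on operators, written as
$$\Lambda(X)=\sum_i\operatorname{tr}(O_iX)\,Y_i,\qquad \operatorname{cost}(\Lambda)=\sum_i\|Y_i\|_1,\tag{2}$$
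where the $O_i$ are tests. Costs add under sums and multiply under tensor products. Moreover, $\|(\Lambda\otimes\mathrm{id})(X)\|_1\le\operatorname{cost}(\Lambda)\|X\|_1$. The Pauli expansion makes the identity map on one qubit a sketch of cost 4. The *error* of $\Lambda$ on a pair of vectors $(\alpha,\beta)$ is $\|\Lambda(\alpha\beta^\dagger)-\alpha\beta^\dagger\|_1$.

We combine sketches through a telescoping identity. Let $\Lambda^{(1)},\dots,\Lambda^{(q)}$ be families of sketches indexed by intervals. We take each to be the scalar 1 on empty intervals and the identity on single qubits. Define
$$\Delta^{(i)}_{(s,t]}=\Lambda^{(i)}_{(s,t-1]}\otimes\mathrm{id}-\Lambda^{(i)}_{(s,t]}.$$
Then $\mathrm{id}_{(s,t]}=\Lambda^{(i)}_{(s,t]}+\sum_{s<u\le t}\Delta^{(i)}_{(s,u]}\otimes\mathrm{id}_{(u,t]}$. Substituting this into its own last factor, for $i=1,\dots,q$ in turn, gives on $I=(s,t]$
$$\mathrm{id}_I=\Gamma_I+\sum_{s=u_0<\cdots<u_q\le t}\Delta^{(1)}_{(u_0,u_1]}\otimes\cdots\otimes\Delta^{(q)}_{(u_{q-1},u_q]}\otimes\mathrm{id}_{(u_q,t]},\tag{3}$$
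where
$$\Gamma_I=\sum_{i=1}^q\ \sum_{s=u_0<\cdots<u_{i-1}\le t}\Delta^{(1)}_{(u_0,u_1]}\otimes\cdots\otimes\Delta^{(i-1)}_{(u_{i-2},u_{i-1}]}\otimes\Lambda^{(i)}_{(u_{i-1},t]}.\tag{4}$$
We call $\Gamma$ the *combination* of the $q$ families. If their costs are at most $R\ge4$, then $\Gamma_I$ is a sketch of cost at most $q(5nR)^q$. Identity (3) is purely algebraic, so it holds for any linear maps on a tensor product. We will also apply it to projectors.

### 2.3 State Estimation using SQuaRT

Algorithm 1 makes $D$ passes. Pass $k$ receives a support system $\mathcal T^{k+1}$, computes an estimate $\sigma^I$ of $\rho_I$ for every interval $I$, and returns a support system $\mathcal T^k$. Only some of these estimates are accurate, and the algorithm does not need to know which. The constant $C_0$ depends only on $D$.

**Algorithm 1 (SQuaRT).**

1. Set $\varepsilon_1=\min(\varepsilon,n^{-C_0})$ and $\varepsilon_{k+1}=\varepsilon_k^{20}$. Let $\mathcal T^{D+1}_J$ be $\mathbb C^2$ on single qubits and zero otherwise.
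2. For $k=D,D-1,\dots,1$, do the following.
   - (a) For each $s$, and for $t=s+1,\dots,n$ in increasing order, put $I=(s,t]$.
     - (i) For $J\subseteq I$, let $\mathcal S_J=\mathcal T^{k+1}_J+\operatorname{supp}(\sigma^{(s,t-1]})_J$, omitting the second term if $J\not\subseteq(s,t-1]$. Enlarge the one-qubit spaces to $\mathbb C^2$.
     - (ii) For each $J\subseteq I$, apply Theorem 3.2 with $\theta=1/1280$ to obtain a sketch with error at most $\varepsilon_k^5$ on all pairs from an orthonormal basis of $\mathcal S_J$. Let $\Gamma_I$ be the combination of 128 copies of this family.
     - (iii) Using fresh copies, estimate the mean of every test in $\Gamma_I$ to within $\varepsilon_k^5$. Insert the estimates in (2), and let $Z$ be the Hermitian part of the result.
     - (iv) Use Lemma C.3 to round $Z$ to a state $\sigma^I$ of width at most $D^2$, or at most $D$ if $s=0$.
   - (b) Call $I$ *consistent* if $\|(\sigma^I)_J-\sigma^J\|_1\le2\varepsilon_k$ for all $J\subseteq I$. Partition $(0,n]$ from left to right, always taking the longest consistent interval. Set $\mathcal T^k_J=\operatorname{supp}(\sigma^I)_J$ if $J$ lies in a part $I$, and $\mathcal T^k_J=0$ otherwise.
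3. Return $\sigma^{(0,n]}$ from the last pass.

Single qubits are consistent, so step (b) is well defined. Each $\mathcal T^k$ is a support system, and the systems in step (i) have size at most $2D^4$ whatever the measurement outcomes.

## 3 Theoretical Properties

We work under the following assumptions.

- **(A1)** The unknown state $\rho$ has width at most a known constant $D$.
- **(A2)** The learner receives independent copies and applies one sequential measurement to each. The choice of measurement may depend on all earlier data.
- **(A3)** Running time counts arithmetic operations. Square roots and eigendecompositions of matrices of bounded size have unit cost.

Assumption (A1) is the only condition on the state, and it includes every MPS of bond dimension $D$. Assumption (A2) excludes entangling gates, ancillas, and quantum memory. Assumption (A3) fixes the model of computation.

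**Theorem 3.1.** *For every $D$ there is a constant $C_D$ with the following property. Under (A1)–(A3), for all $n\ge2$ and $\varepsilon,\eta\in(0,1/2)$, SQuaRT uses at most*
$$(n/\varepsilon)^{C_D}\log(1/\eta)$$
*copies and operations. With probability at least $1-\eta$, it returns a state $\sigma$ of width at most $D$ with $\|\sigma-\rho\|_1\le\varepsilon$. The conclusion also holds if the supplied copies are only within $(\varepsilon/n)^{C_D}$ of $\rho$ in trace norm.*

If $\rho$ is pure, the leading eigenvalue of $\sigma$ is at least $1-\varepsilon/2$. The leading eigenvector is then an MPS of bond dimension at most $D$ whose density matrix is within $2\varepsilon$ of $\rho$. The proof of Theorem 3.1, given in Section A of the supplementary material, relies on the next result.

**Theorem 3.2.** *Fix $D,D'\ge1$ and $\theta\in(0,1)$. There is a constant $C$ such that the following holds for $n\ge2$ and $0<\varepsilon\le n^{-C}$. Given chains $A$ and $B$ of widths $D$ and $D'$ on an interval of at most $n$ qubits, there is a sketch $\Lambda$ on that interval with*
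$$\operatorname{cost}(\Lambda)\le\varepsilon^{-\theta},\qquad\|\Lambda(\alpha\beta^\dagger)-\alpha\beta^\dagger\|_1\le\varepsilon$$
*for all entries $\alpha$ of $A$ and $\beta$ of $B$. It has at most $\varepsilon^{-C}$ terms. It can be computed, and each of its tests can be executed, in $\varepsilon^{-C}$ operations.*

The freedom to take $\theta$ small is what allows an induction on $D+D'$. The proof is in Section B. Two further results, proved in Section C.4, describe the role of the measurement model.

**Corollary 3.3.** *For every $D$ there is a constant $C$ such that, for any $n$-qubit states $\rho,\sigma$ of width at most $D$, some sequential measurement has outcome distributions at total variation distance at least $n^{-C}\|\rho-\sigma\|_1$.*

**Proposition 3.4.** *Suppose that a learner fixes all its single-qubit measurements before seeing any outcome. If it learns every MPS of bond dimension two to trace-norm error less than 1 with probability at least $2/3$, then it uses at least $(4/\pi)^n/3$ copies.*

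Proposition 3.4 is a standard type of averaging argument, included to show that adaptivity cannot be removed.

## 4 Discussion

Theorem 3.1 settles polynomial-time single-qubit tomography for each fixed bond dimension. It is a complexity result and does not give a practical protocol. The accuracy of the first pass is $\varepsilon_1^{20^{D-1}}$, so our exponent grows at least exponentially in $D$. Whether a bound polynomial in both $n$ and $D$ is possible remains open.

Two other questions follow from the analysis. The factor $n^{-C}$ in Corollary 3.3 arises from sums over cut positions, and we do not know whether it can be replaced by a constant depending only on $D$. Also, our tolerance to preparation error is inverse polynomial. Agnostic learning at a constant distance from the model would need a different argument.

---

# Supplementary Material

Throughout, $C$ denotes a constant that may change between occurrences. It depends only on the fixed widths and the other fixed parameters of the statement being proved, and never on $C_0$. Since $n\ge2$, constant factors can be absorbed into $n^C$.

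## A Estimation Error of SQuaRT

### A.1 Proof of Theorem 3.1

Fix a purification $\psi$ of $\rho$, with the reference system placed after qubit $n$. Let $\lambda_1(u)\ge\lambda_2(u)\ge\cdots$ be the eigenvalues of $\rho_{(0,u]}$, padded by zeros. Call $(s,t]$ *$k$-regular* if
$$\lambda_k(u)\ge\varepsilon_k^{1/2}\quad\text{for all }s<u<t.$$
Subintervals of a $k$-regular interval are $k$-regular. Every interval is 1-regular when $C_0$ is large, because $\lambda_1(u)\ge1/D$. The $(D+1)$-regular intervals are the single qubits.

The *leakage* of a subspace of $\mathcal H_J$ with projector $\Pi$ is $\|(1-\Pi)\psi\|^2$. For a state $\sigma$ on $J$, the leakage of $\operatorname{supp}\sigma$ is at most $\|\sigma-\rho_J\|_1$.

Suppose that all estimates in step (iii) have the stated accuracy. We prove two claims by downward induction on $k$.

- **(E$_k$)** In pass $k$, $\|\sigma^I-\rho_I\|_1\le\varepsilon_k$ for every $k$-regular $I$.
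- **(L$_k$)** Every $k$-regular interval splits into at most two intervals $J$ for which $\mathcal T^k_J$ has leakage at most $3\varepsilon_k$.

Claim (L$_{D+1}$) holds by initialization.

Assume (L$_{k+1}$). We prove (E$_k$) by induction on the length of $I$. Decompose the error as
$$\|Z-\rho_I\|_1\le T_1+T_2,$$
where $T_1$ is the error from replacing test means by their estimates and $T_2=\|\Gamma_I(\rho_I)-\rho_I\|_1$. The choice of $\theta$ gives
$$\operatorname{cost}(\Gamma_I)\le n^C\varepsilon_k^{-5\cdot128/1280}=n^C\varepsilon_k^{-1/2}.\tag{5}$$
Hence $T_1\le n^C\varepsilon_k^{9/2}$. Lemma A.1 gives the same bound for $T_2$. For large $C_0$ we obtain $\|Z-\rho_I\|_1\le\varepsilon_k^3$. The state $\rho_I$ has width at most $D^2$, and at most $D$ if $s=0$. Lemma C.3 therefore yields
$$\|\sigma^I-\rho_I\|_1\le10(n\varepsilon_k^3)^{1/2}\le\varepsilon_k.$$

Next, (E$_k$) implies that every $k$-regular interval is consistent. If a part of the greedy partition starts inside a $k$-regular interval, it therefore covers the rest of that interval. So a $k$-regular interval meets at most two parts. Its intersection $J$ with a part $I$ satisfies
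$$\|(\sigma^I)_J-\rho_J\|_1\le2\varepsilon_k+\|\sigma^J-\rho_J\|_1\le3\varepsilon_k.$$
This proves (L$_k$). Claim (E$_1$) for $I=(0,n]$ is the required error bound.

The algorithm uses at most $\varepsilon_D^{-C}$ tests. Conditionally on the past, Hoeffding's inequality shows that $C\varepsilon_D^{-10}\log(1/(\varepsilon_D\eta))$ copies estimate one mean to within $\varepsilon_D^5/2$, with failure probability small enough for a union bound. A preparation error of at most $\varepsilon_D^5/2$ shifts each mean by at most the same amount. Since $\varepsilon_D=\varepsilon_1^{20^{D-1}}$, the sample bound and the robustness statement follow. Section D bounds the running time. ∎

### A.2 Upper Bound for $T_2$

**Lemma A.1.** *Let $I=(s,t]$ be $k$-regular. Assume (L$_{k+1}$), and assume $\|\sigma^{(s,t-1]}-\rho_{(s,t-1]}\|_1\le\varepsilon_k$ if $t>s+1$. Then $T_2\le n^C\varepsilon_k^{9/2}$.*

*Proof.* Let $\Pi_J$ project onto $\mathcal S_J$. By hypothesis,
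$$\|(1-\Pi_J)\psi\|\le\varepsilon_k^{1/2}\quad\text{for }J\subseteq(s,t-1].\tag{6}$$
We will use short products of these projectors to approximate $\psi$ to the much higher accuracy $n^C\varepsilon_k^5$.

Call an interior cut $u$ of $I$ *gapped* if $\lambda_{k+1}(u)<\varepsilon_{k+1}^{1/2}$. The gapped cuts divide $I$ into blocks, each of which is $(k+1)$-regular. By (L$_{k+1}$), each block $K$ has a projector $\Pi'_K$, a tensor product of at most two of the $\Pi_J$, such that
$$\|(1-\Pi'_K)\psi\|\le2(3\varepsilon_{k+1})^{1/2}\le4\varepsilon_k^{10}.\tag{7}$$
Let $M\subseteq(s,t-1]$ be the union of all blocks except the first and the last. It may be empty. Apply (3) on $M$ with $q=20$, treating blocks as sites and using $\Pi_J$ in place of each $\Lambda^{(i)}_J$.

*The remainder.* Each factor $\Delta_J$ is now a difference of two orthogonal projectors. Thus $\|\Delta_J\|\le1$, and (6) gives $\|\Delta_J\psi\|\le2\varepsilon_k^{1/2}$.

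The left endpoint $u$ of $J$ is gapped. Let $r_1,r_2,\dots$ be the right Schmidt vectors of $\psi$ at $u$, and let $P_u$ project onto the first $k$ of them. Since $\Delta_J$ acts to the right of $u$,
$$\|\Delta_J\psi\|^2=\sum_i\lambda_i(u)\|\Delta_Jr_i\|^2.$$
Regularity and the gap at $u$ give, respectively,
$$\|\Delta_JP_u\|\le2\varepsilon_k^{1/4},\qquad\|(1-P_u)\psi\|\le\sqrt D\,\varepsilon_k^5.$$

For one remainder term, with intervals $J_1,\dots,J_{20}$ from left to right, put $\psi_0=\psi$ and $\psi_j=\Delta_{J_j}\psi_{j-1}$. The factors preceding $\Delta_{J_j}$ are contractions acting to the left of its left endpoint $u$, so they commute with $P_u$. Therefore
$$\|\psi_j\|\le2\varepsilon_k^{1/4}\|\psi_{j-1}\|+\sqrt D\,\varepsilon_k^5.$$
It follows that $\|\psi_{20}\|\le C\varepsilon_k^5$. The whole remainder, applied to $\psi$, has norm at most $n^C\varepsilon_k^5$.

*The main term.* Expanding (4) gives a signed sum of at most $n^C$ products. Each has at most 20 projectors $\Pi_J$ and at most 19 identities on single blocks. Replace these identities, and those on the first and last blocks, by the projectors $\Pi'_K$. By (7), this changes the action of each product on $\psi$ by at most $C\varepsilon_k^{10}$.

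Each product now consists of at most 62 projectors $\Pi_J$ whose intervals partition $I$. Expand them in the chosen bases of the $\mathcal S_J$. We obtain a vector
$$\varphi=\sum_{i\le n^C}\alpha_i\otimes\xi_i,\qquad\|\varphi-\psi\|\le n^C\varepsilon_k^5,$$
where each $\alpha_i\in\mathcal H_I$ is a product of at most 62 basis vectors, and each $\xi_i$ is a vector of norm at most one on the complement of $I$.

The marginal of $\varphi\varphi^\dagger$ on $I$ is $X=\sum_{i,j}\langle\xi_j,\xi_i\rangle\alpha_i\alpha_j^\dagger$. Lemma C.2(b), with $b=1$ and $m=64$, gives $\|\Gamma_I(X)-X\|_1\le n^C\varepsilon_k^{9/2}$. Finally, $\|X-\rho_I\|_1\le n^C\varepsilon_k^5$, and (5) completes the proof. ∎

## B Construction of Local Sketches

### B.1 Proof of Theorem 3.2

We first introduce a normal form. Call a chain *isometric* if there are nonzero subspaces $\mathcal B_t\subseteq\mathbb C^D$ such that $A_t$ maps $\mathcal B_{t-1}$ isometrically into $\mathbb C^2\otimes\mathcal B_t$ and vanishes on $\mathcal B_{t-1}^\perp$.

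Label the interval $(0,N]$. If $A_{0,N}$ or $B_{0,N}$ is zero, take $\Lambda=0$. Otherwise put
$$G_t=(A_{t,N}^\dagger A_{t,N})^{1/2},\qquad\widetilde A_t=G_tA_tG_{t-1}^{+},$$
where $+$ denotes the pseudoinverse. The relation $G_{t-1}^2=A_t^\dagger G_t^2A_t$ shows that $\widetilde A$ is isometric, with $\mathcal B_t=\operatorname{range}G_t$, and that $A_{0,N}=\widetilde A_{0,N}G_0$.

The same construction applies after transposing the bond matrices and reversing the order of the qubits. In both directions $\|G_0\|\le\|A_{0,N}\|_F\le\sqrt D$. We call the results the *forward* and *backward* forms of $A$. The entries of $A_{0,N}$ are combinations, with bounded coefficients, of the entries of either form.

For an isometric chain and a unit vector $y\in\mathcal B_s$, let $\omega_{s,u}(y)$ be the marginal of $A_{s,u}y$ on $\mathbb C^D$. It has trace one. For $0<\delta<1$, we say that $(s,t]$ is

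- *mixing* if every unit $y\in\mathcal B_s$ satisfies $\lambda_{\min}(\omega_{s,u}(y))\ge\delta^2/4$ for some $u\in[s,t]$;
- *degenerate* if some unit $y\in\mathcal B_s$ satisfies $\lambda_{\min}(\omega_{s,u}(y))<\delta^2$ for all $u\in[s,t]$.

A chain of width one has no degenerate interval.

We induct on $D+D'$, proving the statement for all $\theta$ at once. If $D=D'=1$, let $\alpha,\beta$ be the normalized entries. Lemma C.1 gives a test with $\operatorname{tr}(O\alpha\beta^\dagger)=1$. The sketch $\Lambda(X)=\operatorname{tr}(OX)\alpha\beta^\dagger$ has cost one and no error.

For the inductive step, set
$$r=2(D+D'),\qquad h=4r+1,\qquad q=h+\lceil h/\theta\rceil,\qquad\delta=\varepsilon^{1/(q-h)}.$$
By enlarging the constant in the theorem, we may assume that $\delta\le n^{-C}$ for any required $C$.

*Step 1: stretches.* Work with the forward forms of both chains. At a cut $s$, choose a $\delta/2$-net of the unit sphere of $\mathcal B_s$ for each chain. Let $t>s$ be the first cut such that every net vector, for both chains, has $\lambda_{\min}(\omega_{s,u})\ge\delta^2$ for some $u\in[s,t]$. If there is no such cut, let $t$ be the last available cut. Call $(s,t]$ a *stretch*.

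The function $y\mapsto\lambda_{\min}(\omega_{s,u}(y))^{1/2}$ is a singular value of a matricization of $A_{s,u}y$, so it is 1-Lipschitz. Hence a stretch that does not exhaust the available qubits is mixing for both chains.

By minimality, $(s,t-1]$ is empty or is degenerate for one of the chains. Apply Lemma B.1 to it, taking adjoints if that chain is $B$, and use the identity sketch on the last qubit. Every stretch thus has a sketch of cost at most $C\delta^{-1}$ and error at most $C\delta^{q-1}$ on pairs of its entries.

Take $r$ successive stretches from the left, covering $(0,p]$. Then take $r$ successive stretches from the right within $(p,N]$, using the backward forms and covering $(p',N]$. Stop earlier if the qubits are exhausted. Let $\Lambda^{\rm out}$ be the tensor product of their sketches.

Let $X=\alpha\beta^\dagger$ for entries $\alpha,\beta$ of the original chains. Expanding over the bond indices at the ends of a stretch shows that its sketch changes $X$ by at most $C\delta^{q-1}$. Telescoping over the stretches gives
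$$\operatorname{cost}(\Lambda^{\rm out})\le C\delta^{-2r},\qquad\|(\Lambda^{\rm out}\otimes\mathrm{id}_{(p,p']})(X)-X\|_1\le C\delta^{q-2r}.\tag{8}$$
If the stretches cover all qubits, take $\Lambda=\Lambda^{\rm out}$. Otherwise all $2r$ stretches are mixing, and we continue.

*Step 2: rank-one boundary conditions.* View $A_{0,N}$ as a matrix-valued vector $\mathbf A\in\mathcal H_{(0,N]}\otimes\mathbb C^{D\times D}$. Lemma B.2 for the forward form gives
$$\mathbf A=\sum_if_i\otimes a_i(\mathbf A),$$
with vectors $f_i$ and linear functionals $a_i$ on $\mathcal H_{(0,p]}$. Here $a_i(\mathbf A)=\widetilde A_{p,N}K_iG_0$ with $\operatorname{rank}K_i\le1$. So all matrices occurring in $a_i(\mathbf A)$ have their row spaces in one line.

The backward form similarly gives $\mathbf A=\sum_jc_j(\mathbf A)\otimes g_j$ on $(p',N]$, where all matrices occurring in $c_j(\mathbf A)$ have their column spaces in one line.

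These operations act on disjoint qubits. Consequently $(a_i\otimes c_j)(\mathbf A)$ is a single unit vector $\psi_{ij}\in\mathcal H_{(p,p']}$ tensored with a matrix. Write
$$\mu=(i,j),\qquad\ell_\mu=a_i\otimes c_j,\qquad F_\mu=f_i\otimes\psi_\mu\otimes g_j.$$
For each entry $\alpha$ there are scalars $m_\mu(\alpha)$ with
$$\ell_\mu\alpha=m_\mu(\alpha)\psi_\mu,\qquad\alpha=\sum_\mu m_\mu(\alpha)F_\mu,\qquad\sum_\mu\|\ell_\mu\|\|F_\mu\|\le C\delta^{-4D}.\tag{9}$$
Define $\ell'_\nu$, $\psi'_\nu$ and $F'_\nu$ in the same way for $B$.

*Step 3: crossing the middle.* By Lemma C.1, choose tests $O_{\mu\nu}$ on $(p,p']$ with $\operatorname{tr}(O_{\mu\nu}\psi_\mu\psi_\nu'^\dagger)=1$. Define
$$\Theta(Y)=\sum_{\mu,\nu}\operatorname{tr}\!\big(O_{\mu\nu}\,\ell_\mu Y\ell_\nu'^\dagger\big)\,F_\mu F_\nu'^\dagger.$$
By (9), $\Theta(\alpha\beta^\dagger)=\alpha\beta^\dagger$ for all pairs of entries, and $\|\Theta(Y)\|_1\le C\delta^{-2r}\|Y\|_1$.

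Put $\Lambda=\Theta\circ(\Lambda^{\rm out}\otimes\mathrm{id})$. If $\Lambda^{\rm out}$ has terms $(O_i,Y_i)$, then
$$\Lambda(X)=\sum_{i,\mu,\nu}\operatorname{tr}\big((O_i\otimes O_{\mu\nu})X\big)\,(\ell_\mu Y_i\ell_\nu'^\dagger)\,F_\mu F_\nu'^\dagger.$$
Each $O_i$ is a product of tests on the stretches, and $\ell_\mu Y_i\ell_\nu'^\dagger$ is a scalar. Hence $\Lambda$ is a sketch. In either case, (8) gives
$$\operatorname{cost}(\Lambda)\le C\delta^{-4r}\le\delta^{-h}\le\varepsilon^{-\theta},\qquad\|\Lambda(X)-X\|_1\le C\delta^{q-4r}\le\delta^{q-h}=\varepsilon.$$

Every test produced by the recursion is a product of Pauli operators and tests from Lemma C.1. That lemma works in any order of the qubits, so these tests can be taken left to right on the backward stretches too. Section D verifies the computational claims. ∎

### B.2 Degenerate Intervals

**Lemma B.1.** *Let $D\ge2$, assume Theorem 3.2 for widths $(D-1,D')$, and fix an integer $q\ge2$. There is a constant $C$ such that the following holds for $\delta\le n^{-C}$. If $(s,t]$ is degenerate for an isometric chain $A$ of width $D$, and $B$ has width $D'$, then there is a sketch on $(s,t]$ with cost at most $\delta^{-1}$ and error at most $\delta^{q-1}$ on pairs of entries of $A$ and $B$.*

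*Proof.* Let $y$ witness degeneracy. Let $v_u$ and $x_u$ be unit eigenvectors of $\omega_{s,u}(y)$ for its largest and smallest eigenvalues. Then $\omega_{s,u}(y)\succeq v_uv_u^\dagger/D$. Propagating this inequality along the chain gives
$$\|x_{u'}^\dagger A_{u,u'}v_u\|^2\le D\,x_{u'}^\dagger\omega_{s,u'}(y)x_{u'}\le D\delta^2\quad\text{for }s\le u\le u'\le t.\tag{10}$$

Put $P_u=1-x_ux_u^\dagger$ and $Q_u=1-v_uv_u^\dagger$, and define
$$A'_u=P_uA_uP_{u-1},\qquad A''_u=Q_uA_uQ_{u-1},$$
with $A'_{u,u}=P_u$ and $A''_{u,u}=Q_u$. In orthonormal bases of the ranges of these projectors, $A'$ and $A''$ are chains of width $D-1$.

Fix $(a,b]\subseteq(s,t]$. Insert $1=Q_u+v_uv_u^\dagger$ at each cut, and group the terms by the first occurrence of $v_uv_u^\dagger$:
$$A_{a,b}=A''_{a,b}+A_{a,b}v_av_a^\dagger+\sum_{a<u\le b}A_{u,b}v_uv_u^\dagger A_uA''_{a,u-1}.\tag{11}$$
Similarly, group the terms of $A_{u,b}-A'_{u,b}$ by the last occurrence of $x_{u'}x_{u'}^\dagger$. Each of the at most $n+1$ groups is a contraction applied to $x_{u'}x_{u'}^\dagger A_{u,u'}$. By (10),
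$$\|(A_{u,b}-A'_{u,b})v_u\|\le(n+1)\sqrt D\,\delta.$$
Substitute this in (11). Every entry of $A_{a,b}$ is then within $n^C\delta$ of a linear combination of products of at most three factors: an entry of $A''$, a one-qubit basis vector, and an entry of $A'$. The absolute values of the coefficients sum to at most $n^C$.

Apply the induction hypothesis with error $\delta$ and exponent $\theta_0=1/(24q)$ to $(A',B)$ and $(A'',B)$ on every subinterval. Combine the two families by Lemma C.2(b), with $b=2$ and $m=3$. The resulting sketches have cost at most $n^C\delta^{-1/(2q)}$. By the approximation above, their error on pairs of entries of $A$ and $B$ is at most $n^C\delta^{1-1/(2q)}$, on every subinterval.

Finally, combine $q$ copies of this new family. By Lemma C.2(a), the cost is at most $n^C\delta^{-1/2}$ and the error is at most $n^C\delta^{q-1/2}$. Taking $\delta\le n^{-2C}$ proves the lemma. ∎

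### B.3 Mixing Intervals

For a map $V:\mathbb C^d\to\mathcal H_J\otimes\mathbb C^D$ and a linear functional $a$ on $\mathcal H_J$, call the matrix $V[a]=(a\otimes1)V$ a *slice*. Its kernel is understood as a subspace of $\mathbb C^d$.

**Lemma B.2.** *Let $A$ be isometric of width $D$, and let $(0,p]$ be a union of at least $2D$ consecutive mixing intervals. Then*
$$A_{0,p}=\sum_{i\le C}f_i\otimes A_{0,p}[a_i],\qquad\operatorname{rank}A_{0,p}[a_i]\le1,\qquad\sum_i\|f_i\|\|a_i\|\le C\delta^{-2D}.$$

*Proof.* We use two elementary facts.

First, $V=\sum_lf_l\otimes V[f_l^\dagger]$ for an orthonormal basis $(f_l)$ of the span of the entries of $V$. For $d\le D$, this *plain expansion* has at most $D^2$ terms.

Second, suppose that the marginal of $\xi\in\mathcal H_J\otimes\mathbb C^D$ on $\mathbb C^D$ has smallest eigenvalue at least $\kappa^2$. The Schmidt decomposition gives functionals $a(z)$, linear in $z\in\mathbb C^D$, with
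$$(a(z)\otimes1)\xi=z,\qquad\|a(z)\|\le\|z\|/\kappa.\tag{12}$$

We show that two mixing intervals $(s,s']$ and $(s',t]$ lower the rank by one. Let $U:\mathbb C^d\to\mathcal B_s$ be an isometry with $d\ge2$, and put $V_u=A_{s,u}U$.

Mixing of the first interval, applied to $Ue_1$, gives a cut $u_1\in[s,s']$ and functionals $a(z)$ with $V_{u_1}[a(z)]e_1=z$ and $\|a(z)\|\le2\|z\|/\delta$. The map $z\mapsto V_{u_1}[a(z)]e_2$ is linear on $\mathbb C^D$. Let $z_0$ be a unit eigenvector, with eigenvalue $\lambda$. The slice $K=V_{u_1}[a(z_0)]$ satisfies
$$Ke_1=z_0,\qquad K(e_2-\lambda e_1)=0.$$

The matrix $\omega_{u_1,s'}(z_0)$ has trace one, so it dominates $yy^\dagger/D$ for some unit $y\in\mathcal B_{s'}$. Mixing of the second interval gives a cut $u_2\in[s',t]$ with $\lambda_{\min}(\omega_{u_1,u_2}(z_0))\ge\delta^2/(4D)$. Apply (12) again, obtaining functionals $b(z)$ on $(u_1,u_2]$, and put $c(z)=a(z_0)\otimes b(z)$. Then $\|c(z)\|\le C\delta^{-2}\|z\|$. The slice $V_{u_2}[c(z)]=A_{u_1,u_2}[b(z)]K$ has a nontrivial kernel and sends $e_1$ to $z$.

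For any unit functional $a$ on $(s,u_2]$, put $z=V_{u_2}[a]e_1$ and write $a=c(z)+(a-c(z))$. Both summands give slices with nontrivial kernel, because the second slice kills $e_1$. Make this replacement in the plain expansion of $V_{u_2}$, and append the plain expansion of $A_{u_2,t}$. We obtain
$$V_t=\sum_{i\le C}f_i\otimes V_t[a_i],\qquad\operatorname{rank}V_t[a_i]\le d-1,\qquad\sum_i\|f_i\|\|a_i\|\le C\delta^{-2}.$$

Start with an isometry onto $\mathcal B_0$. Factor each resulting slice as $U'G$, where $U'$ is an isometry onto its range, and repeat the construction for $U'$ on the next two intervals. Slices that already have rank at most one are continued by plain expansions. After at most $D-1$ rounds all ranks are at most one, and the bounds multiply. Plain expansions cover any remaining qubits. ∎

## C Auxiliary Lemmas

### C.1 Balanced Measurements

**Lemma C.1.** *For unit vectors $\alpha,\beta\in\mathcal H_J$, there is a test $O$ with $\operatorname{tr}(O\alpha\beta^\dagger)=1$.*

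*Proof.* The difference between the marginals of $\alpha$ and $\beta$ on the first qubit is a traceless Hermitian $2\times2$ matrix. Choose a basis in which its diagonal vanishes. Each outcome then has the same probability under both states. Repeat with the normalized conditional states, using any basis after an outcome of probability zero. This gives $|\langle o|\alpha\rangle|=|\langle o|\beta\rangle|$ for every $o$. Choose phases $c(o)$ that make $c(o)\langle\beta|o\rangle\langle o|\alpha\rangle$ nonnegative. These numbers sum to one. ∎

### C.2 Combining Sketches

A *dictionary* assigns to each nonempty interval a list of at most $w$ vectors of norm at most one, where $w$ is a constant. We require that, whenever an interval is split in two, each listed vector is a combination of products of listed vectors with coefficients of modulus at most one. The entries of a chain form a dictionary, and so do orthonormal bases of a support system.

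A family of sketches is *$(R,\varepsilon)$-accurate* for dictionaries $(\mathcal U,\mathcal V)$ if, on every interval, its cost is at most $R$ and its error on listed pairs is at most $\varepsilon$. We assume $R\ge4$.

**Lemma C.2.**

*(a) The combination of $q$ copies of an $(R,\varepsilon)$-accurate family is $(n^CR^q,n^C\varepsilon^q)$-accurate for the same dictionaries.*

*(b) Let $\Lambda^{(i)}$ be $(R,\varepsilon)$-accurate for $(\mathcal U^i,\mathcal V)$, for $i=1,\dots,b$. Combine the sequence $\Lambda^{(1)},\dots,\Lambda^{(b)}$ repeated $2m$ times. The result has cost at most $n^CR^{2mb}$. Its error on $(\alpha,\beta)$ is at most $n^CR^{2mb}\varepsilon$ whenever $\alpha$ and $\beta$ are each tensor products of at most $m$ factors on consecutive intervals, every factor of $\alpha$ belongs to some $\mathcal U^i$ or is a one-qubit unit vector, and every factor of $\beta$ belongs to $\mathcal V$.*

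*Proof.* The cost bounds follow from (4). Expanding across the last cut of $J$ shows that an accurate family satisfies $\|\Delta_J(\alpha\beta^\dagger)\|_1\le C\varepsilon$ on listed pairs.

For (a), consider one remainder term in (3), and expand $\alpha$ and $\beta$ across its cuts. There are at most $C$ resulting products, and each of the $q$ factors $\Delta$ contributes at most $C\varepsilon$. Summing over at most $n^q$ remainder terms proves the claim.

For (b), group the factors of a remainder term into $2m$ consecutive rounds of $b$ factors. The two product decompositions have at most $2(m-1)$ interior cuts in total. Some round therefore lies inside one factor of $\alpha$ and one factor of $\beta$.

If that factor of $\alpha$ occupies a single qubit, the term vanishes, because $\Delta=0$ on single qubits. Otherwise the factor belongs to some $\mathcal U^i$. Expand across the endpoints of the interval assigned to $\Delta^{(i)}$ in that round. This map contributes at most $C\varepsilon$, and every other $\Delta$ has cost at most $5R$. Summing over the remainder terms proves the claim. ∎

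### C.3 Rounding

The next lemma is a version of sequential tensor-train truncation (Oseledets, 2011).

**Lemma C.3.** *From a Hermitian operator $Z$ on $I=(s,t]$ and an integer $d$, one can construct a state $\sigma$ of width at most $d$ with the following property. If a state $\rho$ on $I$ has width at most $d$ and $\|Z-\rho\|_1\le\zeta\le1$, then $\|\sigma-\rho\|_1\le10\sqrt{n\zeta}$.*

*Proof.* Put $W_s=\mathbb C$. For $u=s+1,\dots,t$, compress the partial trace $Z_{(s,u]}$ to $W_{u-1}\otimes\mathbb C^2$. Let $W_u$ be spanned by its $d$ leading eigenvectors, or by all of them if there are fewer. Let $\Pi_u$ project onto $W_u$.

The corresponding compression of $\rho_{(s,u]}$ has rank at most $d$, so a subspace of the same dimension as $W_u$ captures its whole trace. Comparing this subspace with $W_u$ gives $\operatorname{tr}(\Pi_u\rho)\ge\operatorname{tr}(\Pi_{u-1}\rho)-2\zeta$. Hence $\operatorname{tr}(\Pi_t\rho)\ge1-2n\zeta$.

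The gentle measurement inequality $\|\Pi\rho\Pi-\rho\|_1\le2\{1-\operatorname{tr}(\Pi\rho)\}^{1/2}$ (cf. Winter, 1999) follows by applying Cauchy–Schwarz to $(1-\Pi)\rho$ and $\Pi\rho(1-\Pi)$. Let $Z'$ be the positive part of $\Pi_tZ\Pi_t$. The negative part has trace norm at most $\zeta$, so
$$\|Z'-\rho\|_1\le2\sqrt{2n\zeta}+2\zeta.$$
Take $\sigma=Z'/\operatorname{tr}Z'$, or any state on $W_t$ if $Z'=0$. This at most doubles the error. The marginal of $\sigma$ on $(s,u]$ is supported on $W_u$, so $\sigma$ has width at most $d$. ∎

### C.4 Proofs of Corollary 3.3 and Proposition 3.4

*Proof of Corollary 3.3.* The spaces $\operatorname{supp}\rho_J+\operatorname{supp}\sigma_J$ form a support system of size $w=2D^2$. Apply Theorem 3.2 to an orthonormal basis of its space on $(0,n]$, with $\theta=1/2$ and $\varepsilon=n^{-C}\le1/(2w^2)$. Expanding $H=\rho-\sigma$ in this basis gives $\|\Lambda(H)-H\|_1\le\|H\|_1/2$. Therefore
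$$\tfrac12\|H\|_1\le\|\Lambda(H)\|_1\le n^{C/2}\max_i|\operatorname{tr}(O_iH)|.$$
For any test, $|\operatorname{tr}(OH)|$ is at most twice the total variation distance between the outcome distributions of its measurement. ∎

*Proof of Proposition 3.4.* Take the two states in (1), with independent Haar-random bases $(a_i,b_i)$. They are orthogonal and have bond dimension two. Under a fixed product measurement with one-qubit effects $E_{i,o}$, their total variation distance is at most $\prod_i\sum_o|a_i^\dagger E_{i,o}b_i|$.

For a unit vector $v$,
$$\mathbb E|a_i^\dagger vv^\dagger b_i|=\int_0^1\sqrt{x(1-x)}\,dx=\pi/8.$$
Since $\sum_o\operatorname{tr}E_{i,o}=2$, the expected distance for one copy is at most $(\pi/4)^n$. For $T$ copies it is at most $T(\pi/4)^n$, also after averaging over the learner's randomness. A successful learner requires distance at least $1/3$ for every choice of the bases. ∎

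## D Computation

We check that all objects above have polynomial-size descriptions. In every sketch that we construct:

- each $Y_i$ is a matrix product operator of bounded bond dimension;
- each test is a product of a bounded number of Pauli operators and balanced tests for pairs of MPSs of bounded bond dimension.

Both properties hold in the base case and are preserved by (4). They are also preserved by Step 3 of Section B.1. Indeed, the vectors and functionals in Lemma B.2 are obtained from entries of chains by a bounded number of sums and tensor products. Inner products and partial traces of such objects take polynomial time by sequential contraction. A balanced test is executed by updating the two conditional MPSs after each outcome, and the same computation gives its final phase.

In Theorem 3.2, the nets have $\delta^{-C}$ points. The matrices $\omega_{s,u}(y)$ have bounded size and are updated one qubit at a time. The search that defines a stretch also supplies the witness needed in Lemma B.1. Each call makes $n^C$ recursive calls, at accuracies that are fixed powers of $\varepsilon$. The recursion has depth at most $D+D'$, and each combination has a bounded number of factors. The number of terms and the running time are therefore at most $\varepsilon^{-C}$.

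In Algorithm 1, $Z$ is a sum of polynomially many matrix product operators of bounded bond dimension. Each compression in Lemma C.3 has size at most $2D^2$ and is computed term by term. All marginals of the rounded states have bounded rank, so their supports and trace distances are computed from Gram matrices of bounded size. There are $D$ passes, each with at most $n^2$ estimation steps and $n^4$ consistency comparisons. The total running time is at most $(n/\varepsilon)^{C_D}\log(1/\eta)$.
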